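# Undecidability for Real Varieties in a Deformation Class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a deformation class of complex manifolds for which no algorithm can decide whether a given manifold is the real part of a real algebraic variety in the class. Already the torus bundles over a torus that occur as real parts can encode an arbitrary computably enumerable set.

## 1. Introduction

Two compact Kähler manifolds are *deformation equivalent* if they can be joined by a finite chain of proper holomorphic submersions with connected smooth bases and Kähler fibers. A *real variety* in a deformation class $\mathcal D$ is a projective manifold $X\in\mathcal D$ together with an anti-holomorphic involution $\operatorname{conj}$. Its *real part* $X_{\mathbb R}$ is the fixed point set of $\operatorname{conj}$.

A basic problem of real algebraic geometry, extending the first part of Hilbert's sixteenth problem, is to fix $\mathcal D$ and find the manifolds that occur as $X_{\mathbb R}$, cf. [KK]. The usual method is to prove prohibitions and construct examples until the two meet. We show that there is a class, of a very simple kind, in which this cannot be done.

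**1.1. Theorem.** *For every computably enumerable set $K\subset\mathbb N$ there are a deformation class $\mathcal D$ and a computable sequence $M_0,M_1,\dots$ of principal torus bundles over a torus such that the following conditions are equivalent:*

1. *$k\in K$;*
2. *$M_k$ is diffeomorphic to the real part of a real variety in $\mathcal D$;*
3. *$M_k$ is homotopy equivalent to a component of the real part of a real variety in $\mathcal D$.*

*One can take for $\mathcal D$ the class of $\mathbb P(\mathcal O\oplus L)\times(\mathbb P^1)^{r-1}$, where $L$ is a line bundle on a power of the elliptic curve $\mathbb C/\mathbb Z[i]$. Its dimension can be any sufficiently large integer.*

The bundles $M_k$ are given explicitly by their Chern classes. If $K$ is undecidable, its complement is not computably enumerable, and we obtain the following statement.

**1.2. Corollary.** *In every sufficiently large dimension there is a deformation class $\mathcal D$ for which no algorithm decides whether a given closed manifold is the real part of a real variety in $\mathcal D$. Moreover, no algorithm lists the torus bundles over a torus that do not occur. Thus $\mathcal D$ admits no effective complete system of prohibitions.*

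Nothing of this kind happens for varieties of a given degree in a projective space. Their real parts form a finite list, which can be found by quantifier elimination. Finiteness also holds in each deformation class of curves and surfaces (see [Kh]), of ruled manifolds over curves [We], and of compact hyperkähler manifolds. The last result is due to Degtyarev, Itenberg, and Kharlamov [DIK], who point out that the situation in higher dimensions is essentially unknown. Their paper was our starting point. The varieties with infinitely many real forms discovered by Lesieutre [Le] concern a different problem, the classification up to isomorphism.

Corollary 1.2 is unrelated to the difficulty of recognizing manifolds. The $M_k$ are nilmanifolds, and their homotopy equivalence is decidable [GS]. In particular, for undecidable $K$ the class $\mathcal D$ has infinitely many topological types of real parts, so the finiteness theorem of [DIK] does not extend to arbitrary classes.

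The proof rests on the relation $e^2=p$ between the Euler class $e$ of the real part of a $\mathbb P^1$-bundle and the characteristic class $p$ of the complex bundle. If $p=0$, the Euler class is flexible: every class $4x\wedge y$ occurs for a deformation of the trivial bundle over an abelian variety. If $p$ is the square of a form of large rank, the Euler class is rigid. Combining one rigid bundle with many flexible ones, we turn the realization of $M_k$ into the problem of completing a partial integer matrix to a matrix of small rank. Mori theory shows that the class contains no other real varieties that could realize $M_k$.

Several ideas are borrowed. The use of the hard Lefschetz theorem to exclude extremal contractions goes back to Wiśniewski [Wi]. Degenerations of rank two bundles were studied by Bănică [Ba] and Strømme [St], and ours is obtained by Ferrand's doubling [Fe]. The undecidability of integer matrix completion is due to Shitov [Sh]; we prove the uniform version that we need. The reduction is close in spirit to Remeslennikov's theorem [Re] on epimorphisms of nilpotent groups. For algebraic models of circle bundles, with no control of the deformation class, see Kollár [Ko].

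## 2. Towers of $\mathbb P^1$-bundles

By a *$\mathbb P^1$-bundle* we mean a smooth projective morphism with fibers $\mathbb P^1$.

Let $H$ be a free abelian group of rank $2m$, and let $p_1,\dots,p_r\in\bigwedge^4H_{\mathbb Q}$. Consider the graded ring
$$
\textstyle\bigwedge^*H_{\mathbb Q}[\xi_1,\dots,\xi_r]\big/(\xi_1^2-p_1,\dots,\xi_r^2-p_r),\qquad \deg\xi_j=2 .
$$
We write its real classes of degree two as $\sum a_j\xi_j+b$ with $b\in\bigwedge^2H_{\mathbb R}$. A projective manifold $X$ has *type* $(H;p_1,\dots,p_r)$ if $H^*(X;\mathbb Q)$ is identified with this ring so that

* (a) $H^1(X;\mathbb Z)=H$ and $c_1(X)=\xi_1+\dots+\xi_r$;
* (b) each $\xi_j$ takes even integer values on $\pi_2(X)$;
* (c) each ample class has all $a_j>0$.

Such a manifold has dimension $n=m+r$.

**2.1. Lemma.** *Let $L_1,\dots,L_r$ be line bundles on an abelian variety $A$. Every projective manifold deformation equivalent to the fiber product of the bundles $\mathbb P(\mathcal O\oplus L_j)$ has type $(H^1(A;\mathbb Z);c_1(L_1)^2,\dots,c_1(L_r)^2)$.*

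*Proof.* On the fiber product, let $\xi_j$ be the first Chern class of the relative tangent bundle of the $j$-th factor. Then the ring is as stated, (a) and (b) hold, and every Kähler class has all $a_j>0$. The ring and properties (a), (b) are preserved by parallel transport.

Let $\mu$ generate $\bigwedge^{2m}H$, and let $X$ be a Kähler member of the class. Since $\mu\ne0$, the Albanese map of $X$ is onto, and $\pm\mu$ is the class of its general fiber. Hence a Kähler class $\kappa$ satisfies
$$
0\neq\kappa^r\mu=r!\,a_1\cdots a_r\,\xi_1\cdots\xi_r\,\mu .
$$
Kähler cones are convex, and Kähler classes extend continuously to nearby fibers. So the signs of the $a_j$ do not change along a deformation. $\square$

**2.2. Lemma.** *Let $X$ have type $(H;p_1,\dots,p_r)$. Then each $\xi_j$ has Hodge type $(1,1)$. For any real structure on $X$, the map $\operatorname{conj}^*$ permutes the classes $p_j$.*

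*Proof.* Expanding the square shows that the nonzero multiples of the $\xi_j$ are the only real classes of degree two that lie outside $\bigwedge^2H_{\mathbb R}$ and have square in $\bigwedge^4H_{\mathbb R}$. So every graded automorphism of $H^*(X;\mathbb R)$ permutes the lines $\mathbb R\xi_j$. The circle group defining the Hodge decomposition is compact and connected, so it fixes each $\xi_j$. Since $\operatorname{conj}^*c_1=-c_1$, the map $-\operatorname{conj}^*$ permutes the $\xi_j$. $\square$

We use the cone and contraction theorems [KM, Theorem 3.7]. An extremal ray of the cone of curves is always understood to be one on which $c_1$ is positive. We also need the following facts, due to Ionescu and Wiśniewski [Wi, Theorem 1.1] and to Ando [An, Theorem 3.1], respectively.

**2.3. Theorem.** *Let $\varphi\colon X\to Y$ be the contraction of an extremal ray $R$ of a projective $n$-manifold. Let $l$ be the least value of $c_1(X)$ on a rational curve in $R$.*

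1. *If $\operatorname{Exc}\varphi$ is the union of the fibers of positive dimension and $F$ is an irreducible component of such a fiber, then $\dim\operatorname{Exc}\varphi+\dim F\ge n+l-1$.*
2. *If all fibers have dimension one, then $Y$ is smooth and $\varphi$ is a conic bundle.* $\square$

**2.4. Proposition.** *Let $X$ have type $(H;p_1,\dots,p_r)$. If $r=0$, then $X$ is an abelian variety. If $r>0$, then $X$ has an extremal ray, and for every extremal ray $R$ there is an index $j$ with the following properties:*

1. *$R^\perp\subset N^1(X)_{\mathbb R}$ is the hyperplane $a_j=0$;*
2. *the contraction $\varphi\colon X\to Y$ of $R$ is a $\mathbb P^1$-bundle, and $c_1(T_{X/Y})=\xi_j$;*
3. *$Y$ has type $(H;p_1,\dots,\widehat{p_j},\dots,p_r)$, the identification being given by $\varphi^*$.*

*Proof.* If $r=0$, the Albanese map induces an isomorphism in rational cohomology, so it is finite and onto. Since $c_1(X)=0$, it is unramified, and $X$ is an abelian variety.

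Let $r>0$. Let $\kappa$ be an ample class, and let $h\in\bigwedge^2H$ be the pull-back of an ample class on the Albanese variety. By (a) and (c), the number $c_1(X)\kappa^{r-1}h^m$ is a positive multiple of $\kappa^rh^m>0$. Hence an extremal ray exists.

Let $R$ be any extremal ray and $\varphi\colon X\to Y$ its contraction. Since $R$ contains a rational curve, $h\cdot R=0$. So the Albanese map contracts the fibers of $\varphi$. Let $Z$ be a component of $\operatorname{Exc}\varphi$ of maximal dimension $z$, and put $f=z-\dim\varphi(Z)$. Property (b) gives $l\ge2$, so Theorem 2.3(1), applied at a general point of $Z$, yields
$$
z+f\ge n+1. \tag{1}
$$

We claim that every class $\ell=\sum a_j\xi_j+b$ in $R^\perp=\varphi^*N^1(Y)_{\mathbb R}$ has a vanishing coefficient $a_j$. Suppose not, and let $s>0$. Multiplying $H_{\mathbb R}$ by $s^{-1/2}$ turns the relations of the ring into $\xi_j^2=s^{-2}p_j$ and the class $\ell+sh$ into $\sum a_j\xi_j+s^{-1}b+h$. As $s\to\infty$, we obtain the class $\sum a_j\xi_j+h$ in the cohomology of the product of an abelian variety and $(\mathbb P^1)^r$. Up to the signs of the $\xi_j$ this class is Kähler, so it has the hard Lefschetz property.

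This property is open. Hence, for large $s$, multiplication by $(\ell+sh)^k$ is injective on $H^i(X;\mathbb R)$ whenever $i+k\le n$. On the other hand, $\ell+sh$ is pulled back from $Y$, so $(\ell+sh)^{z-f+1}$ annihilates the nonzero class $[Z]\in H^{2n-2z}(X;\mathbb R)$. By (1), we have $(2n-2z)+(z-f+1)\le n$. This contradiction proves the claim.

By Lemma 2.2, the $\xi_j$ lie in $N^1(X)_{\mathbb R}$. It follows that $R^\perp=\{a_j=0\}$ for some $j$. The classes $\xi_i$ with $i\ne j$ are then pulled back from $Y$, so on each fiber the ample class $c_1(X)$ equals $\xi_j$. Its square $p_j$ vanishes on the fiber. Therefore all fibers have dimension at most one, and (1) gives $Z=X$. By Theorem 2.3(2), $\varphi$ is a conic bundle over a smooth base. A component of a singular conic would have $c_1$-degree one, contrary to (b). So $\varphi$ is a $\mathbb P^1$-bundle.

The subring $\varphi^*H^*(Y;\mathbb Q)$ contains $H$ and the $\xi_i$ with $i\ne j$. By the Leray–Hirsch theorem and a dimension count, it is generated by them. We have $c_1(T_{X/Y})=\xi_j+y$ with $y$ in this subring. The square of $c_1(T_{X/Y})$ comes from the base, as it does for every $\mathbb P^1$-bundle. Hence $2\xi_jy=0$, that is, $y=0$.

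This proves (a) for $Y$. Property (b) follows because $\pi_2(X)\to\pi_2(Y)$ is onto. An ample class on $Y$ has a nef pull-back, so its coefficients $a_i$ are nonnegative. They are positive because the ample cone is open. $\square$

**2.5. Proposition.** *Let $X$ be a real variety of type $(H;p_1,\dots,p_r)$, and let $M$ be an aspherical component of $X_{\mathbb R}$. Then there is a tower of equivariant $\mathbb P^1$-bundles*
$$
X=X^r\to X^{r-1}\to\dots\to X^0
$$
*as in Proposition 2.4, with $X^0$ an abelian variety. The images $M^j\subset X^j$ of $M$ are aspherical components of the real parts, and each $M^j\to M^{j-1}$ is a circle bundle.*

*Proof.* Assume $r>0$, and take $R$, $j$, and $\varphi\colon X\to Y$ as in Proposition 2.4. We first show that $R$ coincides with its conjugate ray $R'$.

Suppose not. Then $R'$ has an index $j'\ne j$. Write an ample class as $\kappa=a_j\xi_j+\varphi^*\kappa'$. For every curve $C\subset Y$,
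$$
0<\kappa^2\cdot\varphi^{-1}(C)=4a_j\,\kappa'\cdot C .
$$
So replacing $a_j$ by zero takes nef classes to nef classes, and the same holds for $a_{j'}$. Consequently, the subspace $\Pi=\{a_j=a_{j'}=0\}$ of $N^1(X)_{\mathbb R}$ contains a relatively open set of nef classes.

Viewed in $N^1(Y)_{\mathbb R}$, the hyperplane $\Pi$ supports a facet of the nef cone. The class $c_1(Y)$ has $a_{j'}=1$, so it is positive on the dual ray. By Proposition 2.4, the contraction $Y\to Y'$ of this ray is a $\mathbb P^1$-bundle.

The composition $X\to Y'$ contracts exactly the curves orthogonal to $\Pi$. Since $\Pi$ is $\operatorname{conj}^*$-invariant, the real structure descends to $Y'$. A fiber over a real point is a Hirzebruch surface with two distinct conjugate rulings. It is therefore $\mathbb P^1\times\mathbb P^1$ with real part $S^2$, and $M$ is an $S^2$-bundle. The fiber is nontrivial in $\pi_2(M)$, since on an orienting cover the Euler class of the vertical tangent bundle takes the value $\pm2$ on it. This is a contradiction.

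Thus $R=R'$, the real structure descends to $Y$, and $M$ is a circle bundle over a component $M'$ of $Y_{\mathbb R}$. The homotopy sequence shows that $\pi_i(M')=0$ for $i\ge3$ and that $\pi_2(M')$ embeds in $\mathbb Z$. A manifold cannot be a $K(\mathbb Z,2)$, so the universal cover of $M'$ is contractible. Induction on $r$ completes the proof. $\square$

Consider now a principal $T^r$-bundle over $T^m$ whose $r$ Chern classes are linearly independent. Its first integral cohomology group is $V=H^1(T^m;\mathbb Z)$. The rational span $\Lambda\subset\bigwedge^2V_{\mathbb Q}$ of the Chern classes is the kernel of the cup product. The next statement is the only prohibition that we need.

**2.6. Corollary.** *Let $X$ be a real variety of type $(H;p_1,\dots,p_r)$, and let a component $M$ of $X_{\mathbb R}$ be homotopy equivalent to such a bundle. Then the restriction $\rho\colon H\to H^1(M;\mathbb Z)=V$ is onto, and its kernel is the $(-1)$-eigenlattice of $\operatorname{conj}^*$. Furthermore, after renumbering the $p_j$, the space $\Lambda$ has a basis $\varepsilon_1,\dots,\varepsilon_r$ such that*
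$$
\varepsilon_j^2-\rho(p_j)\in\langle\varepsilon_1,\dots,\varepsilon_{j-1}\rangle\wedge\textstyle\bigwedge^2V_{\mathbb Q},\qquad j=1,\dots,r. \tag{2}
$$

*Proof.* Take the tower of Proposition 2.5, numbered so that $\xi_j$ corresponds to $X^j\to X^{j-1}$. Choose the origin of $X^0$ in $M^0$. Then $M^0$ is a subtorus of dimension $m$, whose first homology is the invariant sublattice of $H_1(X^0;\mathbb Z)$. Since $\pi_1(M)\to\pi_1(M^0)$ is onto and $b_1(M)=m$, we have $H^1(M^0;\mathbb Z)=V$. This gives the assertion about $\rho$.

The group $\pi_1(M^j)$ is a quotient of $\pi_1(M)$, so it is nilpotent. The fiber of $M^j\to M^{j-1}$ generates an infinite cyclic normal subgroup, which must then be central. Hence this circle bundle is orientable. Let $e_j$ be its Euler class.

Over $M^{j-1}$, the structure group of $X^j\to X^{j-1}$ reduces to $PSL_2(\mathbb R)$, and then to the group of rotations of the sphere about the axis of the real equator. A pole gives a section along which the relative tangent bundle has Euler class $\pm e_j$. Since $\xi_j^2=p_j$, we get
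$$
e_j^2=\rho(p_j)\quad\text{in } H^4(M^{j-1};\mathbb Q). \tag{3}
$$

Let $\Lambda^j$ be the kernel of $\bigwedge^2V_{\mathbb Q}\to H^2(M^j;\mathbb Q)$. By the Gysin sequence, the kernel of $H^2(M^{j-1};\mathbb Q)\to H^2(M^j;\mathbb Q)$ is $\mathbb Qe_j$. So $\dim\Lambda^j$ grows by at most one at each step. As $\Lambda^0=0$ and $\Lambda^r=\Lambda$ has dimension $r$, it grows by exactly one. Hence $e_j$ is the image of some $\varepsilon_j\in\Lambda^j\smallsetminus\Lambda^{j-1}$.

By the Hirsch lemma [GM], the rational cohomology of $M^{j-1}$ is that of the complex $\bigwedge^*V_{\mathbb Q}\otimes\bigwedge^*\langle\eta_1,\dots,\eta_{j-1}\rangle$ with $d\eta_i=\varepsilon_i$. The differential lowers the degree in the $\eta_i$ by one. So the exact elements of $\bigwedge^4V_{\mathbb Q}$ form the right hand side of (2), and (2) follows from (3). $\square$

## 3. Real $\mathbb P^1$-bundles

Let $S=\mathbb P^1\times\mathbb P^1$ carry the standard real structure, so that $S_{\mathbb R}$ is a torus.

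**3.1. Proposition.** *There is a real $\mathbb P^1$-bundle $P\to S$ whose real part is an orientable circle bundle over $S_{\mathbb R}$ with Euler number $\pm4$, and which is connected to $S\times\mathbb P^1$ by a chain of complex algebraic families of $\mathbb P^1$-bundles over $S$.*

*Proof.* Choose real sections $f,g$ of $\mathcal O(1,1)$ whose zero curves meet transversally in a set $Z$ of two real points. Choose a section $h$ of $\mathcal O(2,2)$ that vanishes at neither point. Consider the extensions
$$
0\to\mathcal O_S\to\mathcal F\to\mathcal I_Z(-2,-2)\to0. \tag{4}
$$
Since $\mathcal O(2,2)$ has no higher cohomology, they are classified by their local classes $(w_1,w_2)\in\mathbb C^2$ at the points of $Z$. The sheaf $\mathcal F$ is locally free exactly when $w_1w_2\ne0$. The universal extension puts all these vector bundles in one family over $(\mathbb C^*)^2$.

For real nonzero $w_1,w_2$ the bundle $\mathcal F$ is real. Its real part is an orientable plane bundle, because $\det\mathcal F$ is the square of a real line bundle. The section in (4) has simple zeros at the two points of $Z$. Its Jacobian determinant at the $i$-th point, measured in a fixed real trivialization of $\det\mathcal F=\mathcal O(-2,-2)$, is a constant multiple of $w_i^{-1}$. So changing the sign of $w_2$ changes the index of the second zero only. For one of the two signs, the Euler number is $\pm2$. Let $P=\mathbb P(\mathcal F)$ for this choice. Projectivization doubles the Euler number.

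It remains to show that some bundle (4) is, up to a twist, a limit of trivial bundles. On $S\times\mathbb A^1$, with coordinate $t$ on $\mathbb A^1$, let $\Gamma$ be the curve with ideal
$$
\mathcal I=(f^2,\ ft,\ t^2,\ q),\qquad q=fg-th .
$$
Its support $\{f=t=0\}$ is covered by the open sets $g\ne0$ and $h\ne0$. On the first, $\mathcal I=(q,t^2)$. On the second, $\mathcal I=(q,f^2)$. So $\Gamma$ is a local complete intersection. The identity $g^2f^2-h^2t^2=q(fg+th)$ gives
$$
\frac q{g^2}\wedge t^2=\frac qh\wedge\frac{f^2}h\qquad\text{in }\textstyle\bigwedge^2(\mathcal I/\mathcal I^2),
$$
so the normal bundle of $\Gamma$ has trivial determinant. As $H^2(S\times\mathbb A^1,\mathcal O)=0$, Serre's construction yields a vector bundle $\mathcal E$ with trivial determinant and an exact sequence
$$
0\to\mathcal O\to\mathcal E\to\mathcal I\to0,
$$
in which the section has zero scheme $\Gamma$.

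For $t\ne0$, the bundle $\mathcal E_t$ is an extension of $\mathcal O_S$ by $\mathcal O_S$, and hence is trivial. For $t=0$, the section has zero ideal $(f^2,fg)$. Dividing it by $f$ gives a section of $\mathcal E_0(-1,-1)$ with zero scheme $Z$. Its Koszul complex is a sequence of the form (4). $\square$

Let $E=\mathbb C/\mathbb Z[i]$, with the real structure $z\mapsto i\bar z$. This is the real curve $y^2=x^3+x$. Its real part is a single circle, which the real function $y$ maps homeomorphically onto $\mathbb{RP}^1$.

Put $A=E^m$, so that $A_{\mathbb R}=T^m$, and let $\theta_1,\dots,\theta_m$ be the standard basis of $H^1(A_{\mathbb R};\mathbb Z)$. For $2d\le m$, writing $z_i=u_i+\sqrt{-1}\,v_i$ for the coordinates on $A$, put
$$
\nu=\sum_{i=1}^d\bigl(du_{2i-1}\wedge du_{2i}+dv_{2i-1}\wedge dv_{2i}\bigr),\qquad
\alpha_0=\sum_{i=1}^d\theta_{2i-1}\wedge\theta_{2i}.
$$

**3.2. Corollary.** *Over $A$ there are the following real $\mathbb P^1$-bundles, whose real parts are oriented circle bundles over $A_{\mathbb R}$:*

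1. *for any $x,y\in H^1(A_{\mathbb R};\mathbb Z)$, a bundle with Euler class $4x\wedge y$, connected to $A\times\mathbb P^1$ by a chain of algebraic families of $\mathbb P^1$-bundles over $A$;*
2. *a bundle $\mathbb P(\mathcal O\oplus L)$ with $c_1(L)=2\nu$ and Euler class $4\alpha_0$.*

*Proof.* Every class in $H^1(A_{\mathbb R};\mathbb Z)$ is induced by a real homomorphism $A\to E$, and hence by a real morphism $A\to\mathbb P^1$. For (1), pull back the bundle and the families of Proposition 3.1 by the morphism $A\to S$ corresponding to $x$ and $y$.

The class $\nu=\operatorname{Re}\sum dz_{2i-1}\wedge d\bar z_{2i}$ is integral, of type $(1,1)$, and $\operatorname{conj}^*$-invariant. It restricts to $2\alpha_0$ on $A_{\mathbb R}$. Let $N$ be a line bundle with $c_1(N)=\nu$, and let $N'=\overline{\operatorname{conj}^*N}$, so that $c_1(N')=-\nu$. Interchanging the summands defines a real structure on $N\oplus N'$, whose real part is the plane bundle $N|_{A_{\mathbb R}}$. Then $\mathbb P(N\oplus N')$ is the bundle required in (2). $\square$

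## 4. Proof of Theorem 1.1

**4.1. Lemma.** *Let $U$ be a finite dimensional real vector space, and let $\beta\in\bigwedge^2U$. If $\operatorname{rk}\beta\ge6$, then multiplication by $\beta$ is injective on $\bigwedge^2U$. If $\operatorname{rk}\beta\ge10$, then the only $\alpha\in\bigwedge^2U$ with $\alpha^2=\beta^2$ are $\pm\beta$.*

*Proof.* Write $U=W\oplus W'$, with $\beta\in\bigwedge^2W$ nondegenerate. Multiplication by $\beta$ is injective on $\bigwedge^iW$ for $i<\frac12\dim W$, which gives the first assertion. For the second, note that $(\beta+\alpha)(\beta-\alpha)=0$. The sum of the two factors has rank at least $10$, so one of them has rank at least $6$. The other one is then zero. $\square$

Let $\Phi$ be a set of positions in a matrix $C$. A *completion* of $C$ is a rational matrix that agrees with $C$ outside $\Phi$.

**4.2. Lemma.** *For every computably enumerable set $K\subset\mathbb N$ there are integers $a,b\ge s$, a set $\Phi$ of positions, and a computable sequence of integer $a\times b$ matrices $C_k$ with the following properties:*

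1. *the upper left $s\times s$ block of every completion of $C_k$ is the identity matrix;*
2. *if $k\in K$, then $C_k$ has an integer completion of rank $s$;*
3. *if $C_k$ has a completion of rank $s$ with entries in $\mathbb Z[\frac12]$, then $k\in K$.*

*Proof.* By the Davis–Putnam–Robinson–Matiyasevich theorem [Ma], there is a polynomial equation with integer coefficients that has an integer solution with $z_1=k$ exactly when $k\in K$.

Following J. Robinson [Ro], for each unknown $z$ add an equation saying that $7z^2+2$ is the sum of the squares of three new unknowns. If $z\in\mathbb Z$, then $7z^2+2\equiv1,2,6\pmod 8$, so the new equation has an integer solution by the three squares theorem. If $z=w/2^e$ with $w$ odd and $e\ge1$, then $4^e(7z^2+2)\equiv7\pmod8$, so it has no rational solution.

Introducing further unknowns for monomials, we arrive at a finite system
$$
z^{\mathsf T}Q_\mu z=0,\qquad z=(z_0,\dots,z_l),\quad z_0=1,\quad z_1=k, \tag{5}
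$$
with integer matrices $Q_\mu$ independent of $k$. It is solvable in $\mathbb Z$ if $k\in K$, and it is not solvable in $\mathbb Z[\frac12]$ if $k\notin K$.

Put $s=l+3$. A block matrix $\begin{pmatrix}I_s&B\\ B'&D\end{pmatrix}$ has rank $s$ if and only if $D=B'B$. Let $q_{\mu i}$ be the $i$-th row of $Q_\mu$ and $\delta_i$ the $i$-th unit vector, $0\le i\le l$. Take for the columns of $B$ and the rows of $B'$, respectively, the vectors
$$
\mathbf c=(z,1,0),\quad \mathbf c_{\mu i}=(\delta_i,1,v_{\mu i});\qquad
\mathbf r_{\mu i}=(q_{\mu i},u_{\mu i},1),\quad \mathbf r_\mu=(w_\mu,0,-1).
$$
Here $z_0=1$ and $z_1=k$. The entries $z_2,\dots,z_l$, $u_{\mu i}$, $v_{\mu i}$ and the coordinates of the vectors $w_\mu$ are left free. In $D$ we prescribe only the entries
$$
\mathbf r_{\mu i}\cdot\mathbf c=0,\qquad
\mathbf r_{\mu i}\cdot\mathbf c_{\mu i}=(Q_\mu)_{ii},\qquad
\mathbf r_\mu\cdot\mathbf c_{\mu i}=0,\qquad
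\mathbf r_\mu\cdot\mathbf c=0 .
$$
These equations say in turn that $u_{\mu i}=-q_{\mu i}\cdot z$, that $v_{\mu i}=q_{\mu i}\cdot z$, that $w_\mu=Q_\mu z$, and that $z^{\mathsf T}Q_\mu z=0$.

Let $\Phi$ be the set of free positions, and let $C_k$ have zeros in them. Over any subring of $\mathbb Q$, the completions of $C_k$ of rank $s$ correspond to the solutions of (5). $\square$

**4.3. The class and the manifolds.** With the data of Lemma 4.2, put
$$
m=a+b+10,\qquad d=s+5,\qquad r=|\Phi|+1 .
$$
Let $\mathcal D$ be the deformation class of $\mathbb P(\mathcal O\oplus L)\times(\mathbb P^1)^{r-1}$, where $L$ is the line bundle on $E^m$ given by Corollary 3.2(2). This class does not depend on $k$. Appending columns of prescribed zeros to the $C_k$ raises its dimension $m+r$ to any larger value.

Let $V=V'\oplus V''$, where $V'$ is the free abelian group on $x_1,\dots,x_a,y_1,\dots,y_b$ and $V''=\mathbb Z^{10}$. Fix a unimodular form $\beta\in\bigwedge^2V''$. To an $a\times b$ matrix $C=(c_{ij})$ assign the form
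$$
\omega(C)=\sum c_{ij}\,x_i\wedge y_j,
$$
which has rank $2\operatorname{rk}C$. Identify $V$ with $H^1(T^m;\mathbb Z)$. Define $M_k$ as the principal $T^r$-bundle over $T^m$ with the Chern classes
$$
4\bigl(\beta+\omega(C_k)\bigr)\qquad\text{and}\qquad 4x_i\wedge y_j,\quad(i,j)\in\Phi. \tag{6}
$$
These classes are linearly independent. Denote their rational span by $\Lambda$.

**4.4. Proof of Theorem 1.1.** The implication (2) $\Rightarrow$ (3) is obvious.

*Construction: (1) implies (2).* Let $k\in K$, and let $C$ be an integer completion of $C_k$ of rank $s$. Replacing $C_k$ by $C$ in (6) is an integral change of basis of the lattice spanned by the Chern classes. It changes the bundle by an automorphism of $T^r$ and does not change the total space.

We have $C=\binom{I_s}{B'}(I_s\ \ B)$. Hence $\omega(C)=\sum_{i\le s}x_i'\wedge y_i'$, where the $x_i'$ and $y_i'$ are part of a basis of $V'$. So there is an isomorphism $V\cong H^1(A_{\mathbb R};\mathbb Z)$ taking $\beta+\omega(C)$ to $\alpha_0$.

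Using this isomorphism, form the fiber product $X$ of the bundle of Corollary 3.2(2) and the bundles of Corollary 3.2(1) for the pairs $(x_i,y_j)$, $(i,j)\in\Phi$. Deforming the latter bundles to trivial ones shows that $X\in\mathcal D$. The real part $X_{\mathbb R}$ is the fiber product of oriented circle bundles with Euler classes $4(\beta+\omega(C))$ and $4x_i\wedge y_j$. Therefore it is diffeomorphic to $M_k$.

*Prohibition: (3) implies (1).* Let $X$ be any real variety in $\mathcal D$ such that a component of $X_{\mathbb R}$ is homotopy equivalent to $M_k$. By Lemma 2.1, $X$ has type $(H;\lambda^2,0,\dots,0)$, where $H=H^1(A;\mathbb Z)$ and $\lambda=2\nu$. Let $\rho$ and $\varepsilon_1,\dots,\varepsilon_r$ be as in Corollary 2.6, and put $\alpha=\rho(\lambda)$. We will read off a completion of $C_k$ from the form $\alpha$.

*Step 1: $\alpha$ lies in $\Lambda$.* Every element of $\Lambda$ has the form $c\beta+\varepsilon'$ with $\varepsilon'\in\bigwedge^2V'_{\mathbb Q}$. Let $\varepsilon_j=c\beta+\varepsilon'$ be the first basis vector with $c\ne0$. Then the space $U=\langle\varepsilon_1,\dots,\varepsilon_{j-1}\rangle$ lies in $\bigwedge^2V'_{\mathbb Q}$.

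Grade $\bigwedge^*V_{\mathbb Q}$ by the degree in $V''$. The right hand side of relation (2) has no components of degree $3$ or $4$, whereas $\varepsilon_j^2$ has the component $c^2\beta^2\ne0$ of degree $4$. Hence $p_j\ne0$, so $p_j=\lambda^2$, and
$$
(c\beta+\varepsilon')^2-\alpha^2\in U\wedge\textstyle\bigwedge^2V_{\mathbb Q}. \tag{7}
$$
Write $\alpha=\alpha^{(2)}+\alpha^{(1)}+\alpha^{(0)}$ according to this grading, and compare components in (7).

* In degree $4$ we get $(\alpha^{(2)})^2=c^2\beta^2$. By Lemma 4.1, $\alpha^{(2)}=\pm c\beta$. Changing the sign of $\varepsilon_j$ if necessary, assume that $\alpha^{(2)}=c\beta$.
* In degree $3$ we get $\beta\wedge\alpha^{(1)}=0$. By Lemma 4.1, $\alpha^{(1)}=0$.
* In degree $2$ we get $\beta\otimes(\varepsilon'-\alpha^{(0)})\in\bigwedge^2V''_{\mathbb Q}\otimes U$. Hence $\varepsilon'-\alpha^{(0)}\in U$.

Thus $\alpha\in\varepsilon_j+U\subset\Lambda$. In view of (6), there is a rational completion $C$ of $C_k$ such that
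$$
\alpha=c\bigl(\beta+\omega(C)\bigr),\qquad c\ne0. \tag{8}
$$

*Step 2: $C$ has rank $s$.* Let $\tau=\operatorname{conj}^*$. By Lemma 2.2, $\tau(\lambda^2)=\lambda^2$. Since $\lambda$ has rank $4d\ge10$, Lemma 4.1 gives $\tau\lambda=\pm\lambda$. As $\rho\tau=\rho$ and $\alpha\ne0$, the sign is plus.

Decompose $H\otimes\mathbb Z[\frac12]=H_+\oplus H_-$ into the eigenmodules of $\tau$. Then $\lambda=\lambda_++\lambda_-$ with $\lambda_\pm\in\bigwedge^2H_\pm$. By Corollary 2.6, $\rho$ identifies $H_+$ with $V\otimes\mathbb Z[\frac12]$ and $\lambda_+$ with $\alpha$.

By Lemma 2.2, the Hodge circle group of $X$ fixes $\lambda^2$. By Lemma 4.1 and connectedness, it fixes $\lambda$. So the smallest subspace $W\subset H_{\mathbb Q}$ with $\lambda\in\bigwedge^2W$ is a sub-Hodge structure of dimension $4d$. The involution $\tau$ preserves $W$ and interchanges $W^{1,0}$ and $W^{0,1}$. Hence both of its eigenspaces in $W$ have dimension $2d$. It follows that $\operatorname{rk}\alpha=\operatorname{rk}\lambda_+=2d=2s+10$, and (8) gives $\operatorname{rk}C=s$.

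*Step 3: $C$ has entries in $\mathbb Z[\frac12]$.* Regard a bivector as a homomorphism from the dual module to the module. The formula for $\nu$ shows that the cokernel of $\lambda=2\nu$ is torsion free over $\mathbb Z[\frac12]$. This property passes to direct summands. It therefore holds for $\lambda_+=\alpha$ and then, by (8), for $c\beta$. Since $\beta$ is unimodular, $c$ is a unit of $\mathbb Z[\frac12]$. As $\alpha$ is integral, the entries of $C$ lie in $\mathbb Z[\frac12]$.

By Lemma 4.2(3), $k\in K$. $\square$

*Remark.* The same phenomenon occurs among maximal varieties, those for which the Smith–Thom inequality is an equality. Give $E$ the real structure $z\mapsto\bar z$, so that it becomes the curve $y^2=x^3-x$. The function $y/x$ maps each of its two real circles homeomorphically onto $\mathbb{RP}^1$. Use this function in Corollary 3.2, and replace $N$ by $N^2$, so that $\lambda=4\nu$. For $k\in K$ the construction now gives a real part consisting of $2^m$ copies of $M_k$, and the prohibition is unchanged. Since the classes (6) are even, this real part has total $\mathbb Z/2$-Betti number $2^{2m+r}$, the same as $X$.

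## References

[An] T. Ando, *On extremal rays of the higher dimensional varieties*, Invent. Math. **81** (1985), 347–357.

[Ba] C. Bănică, *Topologisch triviale holomorphe Vektorbündel auf $\mathbb P^n(\mathbb C)$*, J. reine angew. Math. **344** (1983), 102–119.

[DIK] A. Degtyarev, I. Itenberg, V. Kharlamov, *Deformation finiteness for real hyperkähler manifolds*, Mosc. Math. J. **7** (2007), 257–263.

[Fe] D. Ferrand, *Courbes gauches et fibrés de rang 2*, C. R. Acad. Sci. Paris Sér. A **281** (1975), 345–347.

[GM] P. Griffiths, J. Morgan, *Rational Homotopy Theory and Differential Forms*, Birkhäuser, 1981.

[GS] F. Grunewald, D. Segal, *Some general algorithms. II: Nilpotent groups*, Ann. of Math. **112** (1980), 585–617.

[Kh] V. Kharlamov, *Overview of topological properties of real algebraic surfaces*, arXiv:math/0502127.

[KK] V. Kharlamov, Vik. S. Kulikov, *On real structures of rigid surfaces*, Izv. Math. **66** (2002), 133–150.

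[Ko] J. Kollár, *Real algebraic threefolds III. Conic bundles*, J. Math. Sci. (New York) **94** (1999), 996–1020.

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.

[Le] J. Lesieutre, *A projective variety with discrete, non-finitely generated automorphism group*, Invent. Math. **212** (2018), 189–211.

[Ma] Yu. Matiyasevich, *Hilbert's Tenth Problem*, MIT Press, 1993.

[Re] V. N. Remeslennikov, *An algorithmic problem for nilpotent groups and rings*, Sibirsk. Mat. Zh. **20** (1979), 1077–1081.

[Ro] J. Robinson, *Definability and decision problems in arithmetic*, J. Symbolic Logic **14** (1949), 98–114.

[Sh] Ya. Shitov, *How hard is the tensor rank?*, arXiv:1611.01559.

[St] S. A. Strømme, *Deforming rank 2 vector bundles on $\mathbb P^2$*, Math. Ann. **263** (1983), 385–397.

[We] J.-Y. Welschinger, *Deformation classes of real ruled manifolds*, arXiv:math/0212123.

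[Wi] J. A. Wiśniewski, *On contractions of extremal rays of Fano manifolds*, J. reine angew. Math. **417** (1991), 141–157.
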